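\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[numbers]{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand\R{{\mathbb R}}
\newcommand\cS{{\mathcal S}}
\newcommand\cL{{\mathcal L}}
\newcommand\cH{{\mathcal H}}
\newcommand\vep{{\varepsilon}}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title{Almost Everywhere Regularity of the Free Boundary in \\ the Porous Medium Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}{\small
Consider the porous medium equation $u_t=\Delta u^m$, $m>1$, in $\R^n$, $n\geqslant2$, with arbitrary nonnegative integrable initial data. The moving part of its free boundary is the graph of an arrival time, $t=T(x)$. In general $T$ has been known only to be H\"older continuous; smoothness has required large times or structural assumptions that rule out collisions of fronts. We prove that $T$ is $C^\infty$, and that the pressure is smooth and non-degenerate up to the free boundary, outside a relatively closed set of Hausdorff dimension less than $n$. For almost every $t$, the singular points at time $t$ form a set of zero $(n-2)$-dimensional measure. In particular, in the plane the moving free boundary is a smooth curve at almost every time. The proof combines an integral bound for the derivative of the hodograph transform with a trapping argument between shifted travelling waves.}
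\end{abstract}

\section{Introduction}

\subsection{The Porous Medium Equation and its Free Boundary}

Fix $m>1$ and $n\geqslant 2$. Let $u$ be the solution of
\[
u_t=\Delta u^m\quad\hbox{in }\R^n\times(0,\infty),\qquad u(\cdot,0)=u_0\in L^1(\R^n),\quad u_0\geqslant0,\quad u_0\not\equiv0 .
\]
The {\it pressure} $v=\frac m{m-1}u^{m-1}$ is continuous for $t>0$. Where it is positive, it is smooth and satisfies
\begin{equation}\label{pme}
v_t=(m-1)\,v\,\Delta v+|\nabla v|^2 .
\end{equation}
The sets $\Omega(t):=\{x\;|\;v(x,t)>0\}$ increase with $t$ and exhaust $\R^n$; see \cite{Vaz} for these facts. Define
\[
T(x):=\inf\{t>0\;|\;v(x,t)>0\},\qquad
D:=\{x\;|\; v(\cdot,s)\hbox{ vanishes near $x$ for some }s>0\}.
\]
Because disturbances travel with finite speed, $D$ is the complement of the support of $u_0$. The free boundary $\partial\Omega(t)$ has two parts.

\begin{enumerate}
\item[{\bf 1.}] {\bf The Waiting Part}, $\partial\Omega(t)\setminus D$. These points have been on the free boundary since the initial time, and the geometry there is inherited from $u_0$.
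\item[{\bf 2.}] {\bf The Moving Part}, $\partial\Omega(t)\cap D=\{x\in D\;|\;T(x)=t\}$. This is the part that the equation can regularize.
\end{enumerate}

In one dimension the moving part is smooth, and even analytic, until two fronts meet (\citet{AV}, \citet{Ang}). In several dimensions, \citet{CF} proved in 1980 that it is H\"older continuous. It need not be smooth, since fronts collide and holes close; see \citet{AG}.

Higher regularity has been obtained in a number of special situations. For non-degenerate, compactly supported data and large times, the free boundary is Lipschitz (\citet{CVW}), $C^{1,\alpha}$ (\citet{CW}) and $C^\infty$ (\citet{Koch}). \citet{DH} proved short-time smoothness for regular non-degenerate data, and \citet{DHL} proved smoothness for all times under a concavity assumption. \citet{KKV} showed that flat free boundaries are smooth, and deduced smoothness at large times for all compactly supported data. \citet{KZ} obtained non-degeneracy and $C^{1,\alpha}$ regularity for solutions that are monotone in a cone of directions.

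The hypotheses of these theorems exclude collisions. For arbitrary data and times, the results known to us are the H\"older continuity of \cite{CF} and upper bounds for the dimension of the whole free boundary (\citet{TZ}). They do not say that a typical point of the free boundary is smooth. The situation is different for the Stefan problem, whose free boundary in three dimensions is smooth at almost every time (\citet{FRS}; see \citet{Mon} for an earlier planar result on the obstacle problem). Those proofs rest on the obstacle problem and its monotonicity formulas, which are not available for (\ref{pme}).

\medskip
{\bf Our aim is to show that the singular part of the moving free boundary is small, with no assumption on the initial data.}

\subsection{Regular Points and Flat Solutions}

By a {\it solution} we mean a continuous function $v\geqslant0$ such that the corresponding $u$ satisfies $u_t=\Delta u^m$ in the sense of distributions. A {\it plane wave} is an affine function
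\[
\ell(x,t)=a\cdot x+|a|^2t+c,\qquad a\neq0 .
\]
Its positive part $\ell_+$ is a solution.

\begin{definition}\label{def1}
A point $x\in D$ is {\rm regular} if $v=\Phi_+$ in a space-time neighborhood of $(x,T(x))$, where $\Phi\in C^\infty$ and $\nabla\Phi\neq0$. The other points of $D$ are {\rm singular}, and they form the set $\Sigma$.
\end{definition}

At a regular point, (\ref{pme}) gives $\Phi_t=|\nabla\Phi|^2>0$ on $\{\Phi=0\}$. Thus $T$ is $C^\infty$ nearby, $\nabla T\ne0$, and the front moves with normal speed $|\nabla v|=1/|\nabla T|$. The set $\Sigma$ is relatively closed in $D$. Derivatives of $v$ at a regular free boundary point are always understood as those of $\Phi$.

The following result is proved by means of the hodograph transformation. Here $D^j$ denotes space-time derivatives of order $j$.

\begin{proposition}[{\bf Flatness Implies Smoothness}, \cite{KKV}, Theorem 1]\label{KKV}
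There are constants $\delta_0,r_0\in(0,1)$ and $C_j$, depending only on $n$, $m$ and $j$, with the following property. Let $e$ be a unit vector and let $v$ be a solution satisfying
\[
(e\cdot x+t-\delta_0)_+\leqslant v(x,t)\leqslant(e\cdot x+t+\delta_0)_+\quad\hbox{in }B_2\times(-2,2).
\]
Then in $Q=B_{r_0}\times(-r_0,r_0)$ the free boundary is a smooth hypersurface, $v$ is smooth up to it, and
\[
|\nabla v-e|\leqslant\tfrac12,\qquad |D^jv|\leqslant C_j\quad(j\geqslant1)\qquad\hbox{in }Q\cap\{v>0\}.
\]
\end{proposition}

In \cite{KKV} the statement is made on a backward cylinder. The form above follows by placing the top of that cylinder at a free boundary point with a small positive time.

\subsection{The Main Result: Partial Regularity}

Let $\alpha\in(0,1]$ be any exponent such that $v$ is locally $C^\alpha$ in $x$, locally uniformly in $t>0$. By \cite{CF,DF}, there is such an exponent depending only on $n$ and $m$. We write $\cH^s$ for Hausdorff measure.

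\begin{theorem}[{\bf Partial Regularity of the Free Boundary}]\label{mainth}
Let $n\geqslant2$, $m>1$ and $0\leqslant u_0\in L^1(\R^n)$.
\begin{enumerate}
\item The set $\Sigma$ has Hausdorff dimension at most $n-\alpha$. In particular, the regular points form an open subset of $D$ of full Lebesgue measure.

\item For almost every $t>0$,
\[
\cH^{n-2}\big(\Sigma\cap\partial\Omega(t)\big)=0 .
\]

\item Let $n=2$. Then for almost every $t>0$, every point of $\partial\Omega(t)\cap D$ is regular. Suppose also that $u_0$ has compact support, and let $t_w$ be a time at which this support lies in $\Omega(t_w)$. Then for all $t>t_w$ outside a relatively closed set of measure zero, $\partial\Omega(t)$ is a finite union of disjoint closed $C^\infty$ curves.
\end{enumerate}
\end{theorem}

The first step of the proof also gives information at every time.

\begin{theorem}[{\bf Thickness of the Boundary Layer}]\label{th2}
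For each compact $K\subset D$ and each $b>0$ there is a constant $C$ such that
\[
|\{x\in K\;|\;0<v(x,t)<\lambda\}|\leqslant C\lambda\qquad\forall\,\lambda>0,\ t\in(0,b].
\]
Moreover, $T\in H^1_{\rm loc}(D)$, and $\Omega(t)$ has locally finite perimeter in $D$ for every $t>0$.
\end{theorem}

\begin{remark}{\sl
Exceptional times do occur. Let $u_0$ be the indicator function of the union of a ball and a concentric shell. In the gap between them, $T$ attains its maximum on a sphere, which is therefore contained in $\Sigma$. So the bound in the first assertion cannot be smaller than $n-1$, and this is the value we obtain when the pressure is Lipschitz. We do not know whether $n-1$ is correct in general.}
\end{remark}

The method has parallels with that of \citet{CCS}, who proved smoothness of the barrier in the one-dimensional inverse first-passage problem without assuming any initial regularity of it. They pass to the inverse function $x=X(z,t)$ of the solution and bound the $z$-derivative in the resulting hodograph problem. They then carry the information available on an interior level set to the free boundary, by trapping the weak solution between shifted smooth ones. Two difficulties arise for (\ref{pme}) in $\R^n$.

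The first is that there is no direction in which $v$ can be inverted. For a single front in one dimension, however, $|X(z,t)-X(0,t)|$ is the measure of $\{0<v<z\}$, and this makes sense in any dimension. Its derivative in $z$ is the integral of $1/|\nabla v|$ over a level set. We show that a smoothed version of this derivative obeys a transport equation in which $\Delta v$ acts as a rate of absorption. Since $\Delta v$ is bounded below, we obtain an $L^1$ bound in place of the pointwise bound of \cite{CCS}. We also obtain a finite measure $\nu$ that records the total absorption.

The second difficulty is that the trapping really fails at some points. We show that every failure uses up a definite amount of $\nu$. There are two ways in which this can happen. In the first, a blow-up limit has a smooth piece of free boundary on which the Laplacian is positive, and $\nu$ charges the regular set near the singular point. In the second, the limit consists of plane waves that disappear in an instant, and $\nu$ is concentrated in a very short time interval. Both are negligible for almost every time.

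Section 2 recalls the elementary properties of the pressure. Section 3 contains the estimate for the hodograph derivative and the proof of Theorem \ref{th2}. In Section 4 we construct blow-up limits and carry out the trapping. Theorem \ref{mainth} is proved in Section 5.

\section{Basic Properties of the Pressure}

We use the following standard facts \cite{DF,Vaz}. Solutions obey the comparison principle on cylinders. A locally bounded sequence of solutions has a subsequence that converges locally uniformly to a solution, and the convergence is in $C^\infty_{\rm loc}$ on the positivity set of the limit. Finally, the solution of the Cauchy problem satisfies the estimate of \citet{AB},
\begin{equation}\label{AB}
\Delta v\geqslant-\frac{n}{(n(m-1)+2)\,t}\qquad\hbox{in the sense of distributions.}
\end{equation}

Our arguments must apply to blow-up limits as well, so we work in a slightly larger class. For an open interval $I$ and $\theta\geqslant0$, let $\cS(I,\theta)$ be the set of solutions in $\R^n\times I$ with $\Delta v\geqslant-\theta$. For $v\in\cS(I,\theta)$, put
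\[
T(x):=\inf\{t\in I\;|\;v(x,t)>0\},
\]
with $T(x)=\sup I$ if this set is empty. Let $D_0$ be the open set of points near which $v(\cdot,s)$ vanishes for some $s\in I$, and let $D:=\{x\in D_0\;|\;T(x)<\sup I\}$. Regular points are defined as before. By (\ref{AB}), the solution of the Cauchy problem belongs to $\cS((s,\infty),\theta)$ for every $s>0$ and a suitable $\theta$. We write
\[
\theta':=(m-1)\theta,\qquad\kappa:=2n(m-1)+4 .
\]

The next two lemmas are known; see \cite{CF,AuB}. We include the short proofs.

\begin{lemma}\label{le2.1}
Let $v\in\cS(I,\theta)$.
\begin{enumerate}
\item For $s<t$ in $I$ and $y,z\in\R^n$,
\begin{equation}\label{harnack}
v(y,t)\geqslant e^{-\theta'(t-s)}v(z,s)-\frac{|y-z|^2}{4(t-s)} .
\end{equation}
In particular, for $t\in I$ we have $v(x,t)>0$ if and only if $t>T(x)$.
\item If $v(\cdot,s)=0$ in $B_r(x)$ and $v\leqslant r^2/(2\kappa h)$ in $\bar B_r(x)\times[s,s+h]$, then $v(x,s+h)=0$.
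\end{enumerate}
\end{lemma}

\begin{proof}
1. By (\ref{pme}),
\begin{equation}\label{HJ}
v_t\geqslant|\nabla v|^2-\theta'v\qquad\hbox{in }\{v>0\}.
\end{equation}
Let $g$ be the value of $v$ along the segment from $(z,s)$ to $(y,t)$, and let $\xi=(y-z)/(t-s)$. Then $g'\geqslant-\theta'g-|\xi|^2/4$ as long as $g>0$. If the right side of (\ref{harnack}) is positive, this inequality keeps $g$ positive, and integration gives (\ref{harnack}). Otherwise there is nothing to prove.

2. Compare $v$ with the solution $|y-x|^2/[\kappa(s+2h-t)]$.
\end{proof}

\begin{lemma}\label{le2.2}
Let $v\in\cS(I,\theta)$, $x\in D_0$ and $t\in I$. If $t<T(x)$, then $v(\cdot,t)$ vanishes near $x$. Consequently $T$ is continuous on $D_0$, the set $D$ is open, and $\partial\Omega(t)\cap D_0=\{x\in D_0\;|\;T(x)=t\}$.
\end{lemma}

\begin{proof}
Suppose that $v(\cdot,s)=0$ in $B_r(x)$. We may assume that $s<t$. Choose $t_0\in(t,T(x))$. Since $v(x,t_0)=0$, (\ref{harnack}) gives a constant $A$ such that $v(z,s')\leqslant A|z-x|^2$ for all $z$ and all $s'\in[s,t]$. Apply Lemma \ref{le2.1} (2) to the balls $B_{r/2}(y)$ with $y\in B_{r/2}(x)$. It shows that $v(\cdot,s+h)=0$ in $B_{r/2}(x)$ whenever $h\leqslant\min\{1/(8\kappa A),t-s\}$. The step length does not depend on $r$, so we reach the time $t$ in finitely many steps.

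Thus $T$ is lower semi-continuous on $D_0$. It is upper semi-continuous because $\{T<t\}=\Omega(t)$ is open. It also follows that $T=t$ on $\partial\Omega(t)\cap D_0$. Conversely, if $v(\cdot,t)$ vanishes near $x$, then $T(x)>t$ by Lemma \ref{le2.1} (2). So $T(x)=t$ implies $x\in\partial\Omega(t)$.
\end{proof}

\section{The Estimate for the Hodograph Derivative}

For $\lambda>0$ define
\[
\rho_\lambda:=\frac{\lambda}{(\lambda+v)^2}\,{\bf 1}_{\{v>0\}},\qquad
\sigma_\lambda:=\Big(1+\frac{2(m-1)v}{\lambda+v}\Big)\rho_\lambda .
\]
Then $\rho_\lambda\leqslant\sigma_\lambda\leqslant(2m-1)\rho_\lambda$. On $\{v>0\}$, $\rho_\lambda$ is the derivative with respect to $v$ of
\[
G_\lambda:=\frac v{\lambda+v}\in[0,1].
\]
Near a regular point, $\rho_\lambda\,dx$ tends to $d\cH^{n-1}/|\nabla v|$ on $\partial\Omega(t)$ as $\lambda\searrow0$. This is the analogue of the derivative $X_z(0,t)$ in \cite{CCS}. The identity below expresses the transport of $\rho_\lambda$ by the velocity $-\nabla v$, in the spirit of the Lagrangian description of \citet{GMS}.

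The distribution $\Delta v+\theta$ is nonnegative, hence a Radon measure. Therefore the smooth function $\Delta v$ on $\{v>0\}$ is integrable over the intersection of $\{v>0\}$ with any compact subset of $\R^n\times I$. Every integral containing $\rho_\lambda$ or $\sigma_\lambda$ is taken over $\{v>0\}$ only.

\begin{lemma}\label{le3.1}
Let $v\in\cS(I,\theta)$, $[a,b]\subset I$ and $\varphi\in C^1_c(\R^n)$. Set $E_\lambda(t):=\int\varphi^2\rho_\lambda(\cdot,t)\,dx$. Then
\begin{gather}
\int_a^b\rho_\lambda|\nabla v|^2(x,t)\,dt\leqslant1+\theta'(b-a)\qquad\forall\,x\in\R^n,\label{energy}\\
E_\lambda(b)-E_\lambda(a)+\int_a^b\!\!\int\varphi^2\sigma_\lambda\Delta v\,dx\,dt=-2\int_a^b\!\!\int\rho_\lambda\,\varphi\,\nabla\varphi\cdot\nabla v\,dx\,dt.\label{identity}
\end{gather}
If in addition $v(\cdot,a)=0$ on the support of $\varphi$, then
\begin{equation}\label{layer}
\sup_{[a,b]}E_\lambda+\int_a^b\!\!\int\varphi^2\sigma_\lambda(\Delta v+\theta)\,dx\,dt\leqslant C\int|\nabla\varphi|^2dx,
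\end{equation}
where $C$ depends only on $m$ and on upper bounds for $\theta$ and $b-a$.
\end{lemma}

\begin{proof}
By (\ref{HJ}), for $t>T(x)$ we have
\[
\rho_\lambda|\nabla v|^2\leqslant\partial_tG_\lambda+\theta'v\rho_\lambda\leqslant\partial_tG_\lambda+\theta'.
\]
Integration in $t$ gives (\ref{energy}).

Let $F$ be a smooth function on $[0,\infty)$ that vanishes near $0$. Then $F(v)$ is smooth in $\R^n\times I$, and (\ref{pme}) yields
\[
\partial_tF(v)-{\rm div}\,(F(v)\nabla v)+\big[F(v)-(m-1)vF'(v)\big]\Delta v=0 .
\]
Take $F(s)=\lambda(\lambda+s)^{-2}\eta(s/\vep)$, where $\eta$ is smooth, $0\leqslant\eta\leqslant1$, $\eta=0$ on $[0,\frac12]$ and $\eta=1$ on $[1,\infty)$. The expression in square brackets is bounded independently of $\vep$. It vanishes where $v=0$ and equals $\sigma_\lambda$ where $v>\vep$. Multiply by $\varphi^2$, integrate, and let $\vep\searrow0$. Dominated convergence applies by (\ref{energy}) and the integrability of $\Delta v$ on $\{v>0\}$. This proves (\ref{identity}).

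Now suppose that $E_\lambda(a)=0$. Use (\ref{identity}) on $[a,t]$, together with Cauchy's inequality and (\ref{energy}), to obtain
\begin{align*}
E_\lambda(t)+\int_a^t\!\!\int\varphi^2\sigma_\lambda(\Delta v+\theta)
\leqslant{}&\big[(2m-1)\theta+1\big]\int_a^tE_\lambda(s)\,ds\\
&+\big[1+\theta'(b-a)\big]\int|\nabla\varphi|^2 .
\end{align*}
The double integral is nonnegative, so Gronwall's inequality gives (\ref{layer}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
Choose $\varphi\in C^1_c(D)$ with $\varphi=1$ on $K$. By Lemma \ref{le2.2} there is $a>0$ with $a<T$ on the support of $\varphi$. We may increase $b$ so that $T<b$ there. Since $\rho_\lambda\geqslant1/(4\lambda)$ on $\{0<v<\lambda\}$, the first assertion follows from (\ref{layer}).

On the support of $\varphi$, the functions $T_\lambda:=b-\int_a^bG_\lambda\,dt$ converge boundedly to $T$, and $\nabla T_\lambda=-\int_a^b\rho_\lambda\nabla v\,dt$. By (\ref{energy}), $|\nabla T_\lambda|^2\leqslant C\int_a^b\rho_\lambda\,dt$. So (\ref{layer}) bounds $\int\varphi^2|\nabla T_\lambda|^2$ uniformly in $\lambda$, and $T\in H^1_{\rm loc}(D)$.

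Finally, fix $t\in[a,b]$. The function $v(\cdot,t)$ is continuous and satisfies $\Delta v\geqslant-\theta$, so it belongs to $H^1_{\rm loc}$. Testing this inequality with $\varphi^2G_\lambda$ gives
\[
\int\varphi^2\rho_\lambda|\nabla v|^2\leqslant\theta\int\varphi^2+\int|\nabla(\varphi^2)|\,|\nabla v| .
\]
Together with (\ref{layer}) and Cauchy's inequality, this bounds $\int\varphi^2|\nabla G_\lambda|=\int\varphi^2\rho_\lambda|\nabla v|$ uniformly in $\lambda$. Since $G_\lambda(\cdot,t)\to{\bf 1}_{\Omega(t)}$, the perimeter is locally finite.
\end{proof}

\section{Blow-Up Limits and Trapping}

Throughout this section $v\in\cS(I,\theta)$, $x_0\in D$ and $t_0:=T(x_0)$.

\subsection{The Choice of Scales}

The speed of the front at $x_0$ is not known to be positive or finite, so the space and time scales must be chosen separately. We tie them together through the distance from $x_0$ to the positivity set at earlier times. We write $T_k$ and $T_V$ for the arrival times of the functions $v_k$ and $V$ below.

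\begin{lemma}\label{le4.1}
There are positive sequences $r_k,\tau_k\to0$ with $M_k:=r_k^2/\tau_k\to0$, and there is $t_*\in[0,\infty]$, such that the functions
\[
v_k(y,t):=M_k^{-1}\,v(x_0+r_ky,\ t_0+\tau_kt)
\]
have the following properties.
\begin{enumerate}
\item $v_k\in\cS(I_k,\theta\tau_k)$, where the intervals $I_k$ exhaust $\R$, and $v_k(\cdot,-1)=0$ in $B_1$.
\item $v_k\to V\in\cS((-\infty,t_*),0)$ locally uniformly in $\R^n\times(-\infty,t_*)$. For each $t>t_*$, $v_k(\cdot,t)\to\infty$ locally uniformly.
\item If $y_k\to y\in B_1$, then $\min\{T_k(y_k),t_*\}\to T_V(y)$.
\item $T_V(0)=0$, and $T_V(y_*)\leqslant-\frac18$ for some $y_*$ with $|y_*|\leqslant\frac35$.
\end{enumerate}
\end{lemma}

We call $V$ a {\it blow-up limit} of $v$ at $x_0$.

\begin{proof}
Let $d(\tau):={\rm dist}(x_0,\Omega(t_0-\tau))$, which is positive by Lemma \ref{le2.2}. Since $v(x_0,t_0+\tau)>0$, Lemma \ref{le2.1} (2) with $r=\min\{d(\tau),1\}$ and $h=2\tau$ gives
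\[
r^2\leqslant4\kappa\,\tau\,\sup\{v(x,t)\;|\;|x-x_0|\leqslant r,\ |t-t_0|\leqslant\tau\}.
\]
Hence $d(\tau)\to0$. As $v(x_0,t_0)=0$, it follows that $d(\tau)^2/\tau\to0$.

There are arbitrarily small $\tau$ with $d(\tau/8)\leqslant d(\tau)/2$. Otherwise we would have $d(8^{-j}\tau)\geqslant2^{-j}d(\tau)$ for some $\tau$ and all $j$, which contradicts $d(\tau)^2/\tau\to0$. Let $\tau_k\to0$ be a sequence of such values, and let $r_k:=d(\tau_k)$. The first assertion is then clear.

Pass to a subsequence along which $v_k(0,t)$ converges in $[0,\infty]$ for each rational $t$. Let $t_*$ be the supremum of the rationals at which the limit is finite. Since $v_k(0,0)=0$, we have $t_*\geqslant0$. By (\ref{harnack}), the $v_k$ are locally bounded for $t<t_*$ and tend to infinity locally uniformly at each time $t>t_*$. A further subsequence satisfies the second assertion.

Let $y_k\to y\in B_1$. If $T_V(y)<t<t_*$, then $V(y,t)>0$, so $T_k(y_k)<t$ for large $k$. For the opposite bound, note that $V(\cdot,-1)=0$ in $B_1$, so $T_V(y)>-1$. Let $-1<t<T_V(y)$. By Lemma \ref{le2.2}, $V=0$ on $\bar B_{2r}(y)\times[-1,t]$ for some ball $\bar B_{2r}(y)\subset B_1$. On this cylinder $v_k\to0$ uniformly, and $v_k$ vanishes on its base. Lemma \ref{le2.1} (2) gives $v_k(y_k,t)=0$ for large $k$. This proves the third assertion.

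Finally, $T_k(0)=0$. By the choice of $\tau_k$, there are points $y_k$ with $|y_k|\leqslant\frac35$ and $T_k(y_k)<-\frac18$. Passing to a subsequence once more, we deduce the last assertion from the third.
\end{proof}

The third assertion is the reason for taking $r_k=d(\tau_k)$. Uniform convergence alone would allow $v_k$ to be small but positive ahead of the front of $V$, and then no upper barrier would be available.

\subsection{Trapping Between Shifted Waves}

\begin{lemma}\label{le4.2}
Let $y_0\in B_1$ be a regular point of $V$, let $q=(y_0,T_V(y_0))$, and let $\vep>0$. There are a ball $B'\subset B_1$ centered at $y_0$ and a bounded open interval $J\ni T_V(y_0)$ such that, for all large $k$,
\begin{enumerate}
\item every $y\in B'$ is a regular point of $v_k$, and $T_k(y)\in J$;
\item $|D^jv_k-D^jV(q)|\leqslant\vep$ in $(B'\times J)\cap\{v_k>0\}$ for $j=1,2$.
\end{enumerate}
\end{lemma}

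\begin{proof}
Write $V=\Phi_+$ near $q$. The linearization $\ell$ of $\Phi$ at $q$ is a plane wave. Let $\nabla\ell=ce$ with $c>0$ and $|e|=1$. For small $r$, put
\[
N:=\bar B_{2r}(y_0)\times\{|t-T_V(y_0)|\leqslant2r/c\},\qquad h:=\delta_0cr .
\]
Fix $r$ so small that $N\subset B_1\times(-\infty,t_*)$, and that $V=\Phi_+$ and $|\Phi-\ell|\leqslant h/4$ in $N$.

On the compact set $N\cap\{\ell\leqslant-h/2\}$ we have $\Phi<0$, that is, $t<T_V(y)$. By Lemma \ref{le4.1} (3), $v_k$ vanishes on this set for large $k$. Also $|v_k-V|\leqslant h/4$ in $N$ for large $k$. These two facts imply
\[
(\ell-h)_+\leqslant v_k\leqslant(\ell+h)_+\qquad\hbox{in }N .
\]
After scaling space by $r$, time by $r/c$ and pressure by $cr$, this is the hypothesis of Proposition \ref{KKV}. So there is a cylinder $N_0$ about $q$, independent of $k$, in which the free boundary of $v_k$ is regular. In $N_0\cap\{v_k>0\}$ we have $\partial_ev_k>0$, and the derivatives of $v_k$ up to order three are bounded uniformly in $k$.

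Let $\eta>0$ be small, and suppose that $v_k(p)>0$ and $|p-q|\leqslant\eta^2$. The segment from $p$ to $p+(\eta e,0)$ lies in $N_0\cap\{v_k>0\}$. Its endpoint lies in a compact subset of $\{V>0\}$ that does not depend on $p$ or $k$, and there $D^jv_k\to D^j\Phi$ uniformly. Hence
\[
|D^jv_k(p)-D^j\Phi(q)|\leqslant C\eta+o(1)\qquad\hbox{as }k\to\infty,\quad j=1,2 .
\]
Choose $\eta$ with $C\eta<\vep$, and take $B'\times J$ within distance $\eta^2$ of $q$. After shrinking $B'$, Lemma \ref{le4.1} (3) gives $T_k(B')\subset J$ for large $k$.
\end{proof}

\section{Proof of the Main Result}

We first study solutions with $\Delta V\geqslant0$ and show that regular points are dense. We then classify the blow-up limits whose Laplacian vanishes on the regular free boundary. Finally, we estimate the measure $\nu$ near a singular point and conclude by a covering argument.

\subsection{Plane Waves and a Hopf Lemma}

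Let $V\in\cS((-\infty,t_*),0)$ and $P:=\{V>0\}$. As in \cite{AB}, the function $w:=\Delta V\geqslant0$ satisfies
\begin{equation}\label{weq}
\cL w=(m-1)w^2+2|D_y^2V|^2\quad\hbox{in }P,
\end{equation}
where
\[
\cL:=\partial_t-(m-1)V\Delta-2m\nabla V\cdot\nabla .
\]
By (\ref{pme}),
\begin{equation}\label{LV}
\cL V=-(2m-1)|\nabla V|^2\quad\hbox{in }P .
\end{equation}

\begin{lemma}\label{le5.1}
Suppose that $(y_1,t_1)\in P$, $w(y_1,t_1)=0$, and $V(\cdot,t_1)$ has a zero. Then there is a plane wave $\ell$ such that $y_1\in H:=\{\ell(\cdot,t_1)>0\}$ and $V=\ell_+$ in $H\times(-\infty,t_1]$.
\end{lemma}

\begin{proof}
Let $O$ be the component of $\{V(\cdot,t_1)>0\}$ that contains $y_1$, and let $P':=P\cap(O\times(-\infty,t_1])$. Each point of $P'$ is joined to $O\times\{t_1\}$ by a vertical segment in $P$. The Strong Maximum Principle \cite{PW} gives $w=0$ in $P'$, and then (\ref{weq}) gives $D_y^2V=0$ in $P'$.

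Thus $V(\cdot,t_1)$ is affine on $O$. It vanishes on $\partial O$, which is not empty. So its gradient $a$ is nonzero, and $O$ is the half-space on which this affine function is positive. In $P'$ we have $V_t=|\nabla V|^2$, and therefore $\nabla V_t=0$. Along each vertical line over $O$, it follows that $\nabla V=a$ and $V_t=|a|^2$ as long as $V>0$. At earlier times $V=0$, by Lemma \ref{le2.1} (1).
\end{proof}

\begin{lemma}[{\bf Hopf's Lemma at the Free Boundary}]\label{le5.2}
Let $y_0$ be a regular point of $V$. Suppose that $w(y,T_V(y))=0$ for all $y$ near $y_0$. Then the hypotheses of Lemma \ref{le5.1} hold at $(y_0,t_1)$ for some $t_1>T_V(y_0)$.
\end{lemma}

\begin{proof}
Let $s_0:=T_V(y_0)$. Choose a small box $N$ about $(y_0,s_0)$ in which $V=\Phi_+$ and in which $w=0$ on the free boundary. We can arrange that each time slice of $N$ contains a zero of $V$ and meets $P$ in a connected set. If $w$ vanishes at a point of $N\cap P$ with time $t_1>s_0$, then $w(y_0,t_1)=0$ by the Strong Maximum Principle, and we are done.

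Assume instead that $w>0$ in $N\cap P\cap\{t>s_0\}$. Let $q$ be a free boundary point in $N$ with time greater than $s_0$. Let $N'\subset N\cap\{t>s_0\}$ be a small closed space-time ball centered at $q$, and set
\[
g(p):=V(p)-\vep|p-q|^2 .
\]
By (\ref{LV}), for small $\vep>0$ we have $\cL g\leqslant-c<0$ in $N'\cap P$. On the free boundary, $g\leqslant0\leqslant w$. The part of $\partial N'$ on which $g\geqslant0$ is a compact subset of $P$, so $w$ has a positive lower bound there. Hence, for small $\gamma>0$, the function $f:=w-\gamma g$ is nonnegative on $\partial(N'\cap P)$. Since $\cL f\geqslant\gamma c>0$, it has no interior minimum, and $f\geqslant0$ in $N'\cap P$.

Now $f$ is smooth up to the free boundary and $f(q)=0$. At $q$, the operator $\cL$ reduces to differentiation along the vector $(-2m\nabla V,1)$. By (\ref{LV}), this vector points strictly out of $P$. Therefore $\cL f(q)\leqslant0$, which contradicts $\cL f\geqslant\gamma c$.
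\end{proof}

\subsection{The Density of Regular Points}

\begin{lemma}\label{le5.3}
For every $v\in\cS(I,\theta)$, the regular points are dense in $D$.
\end{lemma}

\begin{proof}
Fix $[a,b]\subset I$ and put
\[
g_j(x):=\int_a^b(\Delta v+\theta)\,{\bf 1}_{\{0<v<1/j\}}\,dt .
\]
The functions $g_j$ are locally integrable and decrease to zero almost everywhere. So almost every $x_0\in D$ with $a<T(x_0)<b$ is a Lebesgue point of each $g_j$ and satisfies $g_j(x_0)\to0$. It suffices to show that such an $x_0$ is a limit of regular points.

Let $V$ be a blow-up limit at $x_0$, and let $K\subset B_R\times(-\infty,0)$ be a compact subset of $\{V>0\}$. Since $M_k\to0$, we have $0<M_kv_k<1/j$ on $K$ for large $k$. A change of variables gives
\[
\iint_K(\Delta v_k+\theta\tau_k)\,dy\,dt\leqslant r_k^{-n}\int_{B_{Rr_k}(x_0)}g_j\,dx .
\]
Let $k\to\infty$ and then $j\to\infty$. We find that $\Delta V=0$ in $\{V>0\}\cap\{t<0\}$.

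By Lemma \ref{le4.1} (4), Lemma \ref{le5.1} applies at $(y_*,-\frac1{16})$. It shows that $y_*$ is a regular point of $V$. By Lemma \ref{le4.2}, $x_0+r_ky_*$ is a regular point of $v$ for all large $k$.
\end{proof}

\subsection{Limits that Consist of Plane Waves}

\begin{lemma}\label{le5.4}
Let $V$ be a blow-up limit, and let $A:=\{y\in B_1\;|\;T_V(y)<t_*\}$. Suppose that $\Delta V(y,T_V(y))=0$ at every regular point $y\in A$. Then there are one or two plane waves $\ell_i$, and times $t_i\leqslant t_*$, with the following properties.
\begin{enumerate}
\item $V=(\ell_i)_+$ in $H_i\times(-\infty,t_i)$, where $H_i:=\{\ell_i(\cdot,t_i)>0\}$, or $H_i:=\R^n$ if $t_i=\infty$. In particular, every point of $H_i$ is regular.
\item If $y\in A$ belongs to no $H_i$, then $V>0$ in $\R^n\times(T_V(y),t_*)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The set $A$ is open and nonempty. By Lemmas \ref{le5.2} and \ref{le5.1}, each regular point $y\in A$ comes with a plane wave $\ell$ and a time $s<t_*$ such that
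\[
\ell(y,s)>0,\qquad V=\ell_+\quad\hbox{in }\{\ell(\cdot,s)>0\}\times(-\infty,s].
\]
For each wave $\ell$ that arises in this way, let $t_\ell$ be the supremum of the times $s$ for which this identity holds. Define $H_\ell$ as in the statement.

On $H_\ell$, the function $T_V$ is the affine function defined by $\ell(y,T_V(y))=0$, and this function determines $\ell$. So different waves have disjoint sets $H_\ell$. Three open half-spaces cannot be pairwise disjoint, so there are at most two waves. By Lemma \ref{le5.3} applied to $V$, the sets $H_i$ cover a dense subset of $A$.

Let $y\in A$ belong to no $H_i$. Then $y$ lies on the boundary of one of them. A single closed half-space does not contain a neighborhood of one of its boundary points. By density, there must be two waves, and $y\in\partial H_1\cap\partial H_2$. Thus $H_1$ and $H_2$ are the two sides of one hyperplane, and $t_1=t_2=T_V(y)$ by continuity of $T_V$. At this time $V$ is positive off the hyperplane and grows linearly away from it. By (\ref{harnack}), $V$ is positive everywhere at later times.
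\end{proof}

\subsection{The Absorption Near a Singular Point}

Let $v\in\cS(I,\theta)$, and let $U$ be an open set whose closure is a compact subset of $D$. Choose $[a,b]\subset I$ with $a<T<b$ on $\bar U$. Define measures on $\bar U$ by
\[
\nu_\lambda(B):=\int_B\int_a^b\sigma_\lambda\,(\Delta v+\theta)\,dt\,dx .
\]
By (\ref{layer}), their masses are bounded uniformly in $\lambda$. Fix a weak limit $\nu$ along a sequence $\lambda\searrow0$. It is a finite measure, and $\nu(B)\geqslant\varliminf_{\lambda\searrow0}\nu_\lambda(B)$ for every compact $B$.

Let $x_0\in U$, and let $\rho_\lambda^k,\sigma_\lambda^k$ be the weights associated with the functions $v_k$ of Lemma \ref{le4.1}. Changing variables, we see that for a closed ball $B$, a bounded interval $J$ and all large $k$,
\begin{equation}\label{scaling}
\nu(x_0+r_kB)\geqslant r_k^{n-2}\tau_k\ \varliminf_{\lambda\searrow0}\int_B\int_J\sigma^k_\lambda\,(\Delta v_k+\theta\tau_k)\,dt\,dy .
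\end{equation}

\begin{proposition}\label{prop2}
Let $x_0\in\Sigma\cap U$, and let $r_k,\tau_k$ be as in Lemma \ref{le4.1}. There are $\beta\in(0,1)$ and $c>0$, depending on $x_0$, such that the balls $B^k:=\bar B_{\beta r_k}(x_0)$ satisfy one of the following alternatives for all large $k$:
\begin{align*}
{\rm(i)}\quad&\nu(B^k\setminus\Sigma)\geqslant c\,r_k^{n-2}\tau_k\quad\hbox{and}\quad\osc_{B^k}T\leqslant\tau_k/c;\\
{\rm(ii)}\quad&\nu(B^k)\geqslant c\,r_k^{n-2}\tau_k\quad\hbox{and}\quad\osc_{\Sigma\cap B^k}T=o(\tau_k).
\end{align*}
\end{proposition}

\begin{proof}
Let $V$ be the blow-up limit.

\medskip
{\it Case 1: there is a regular point $y_0\in B_1$ of $V$ at which $\Delta V(y_0,T_V(y_0))>0$.}

By Lemma \ref{le4.2}, there are a closed ball $B\subset B_1$, a bounded open interval $J$ and a constant $c_1>0$ with the following properties for large $k$. The ball $B$ consists of regular points of $v_k$, we have $T_k(B)\subset J$, and
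\[
\Delta v_k\geqslant c_1,\qquad|\partial_tv_k|\leqslant1/c_1\qquad\hbox{in }(B\times J)\cap\{v_k>0\}.
\]
For $y\in B$, the function $v_k(y,\cdot)$ passes from zero to a positive value within $J$. Hence
\[
\varliminf_{\lambda\searrow0}\int_J\sigma_\lambda^k\,\Delta v_k\,dt\geqslant c_1^2\,\varliminf_{\lambda\searrow0}\int_J\Big|\partial_t\frac{v_k}{\lambda+v_k}\Big|\,dt\geqslant c_1^2 .
\]
Choose $\beta<1$ with $B\subset\bar B_\beta$. Fatou's lemma and (\ref{scaling}) give the first inequality in (i).

For the second, note that $T_k\geqslant-1$ in $B_1$. Also $v_k(y_*,-\frac1{16})$ has a positive limit, so (\ref{harnack}) gives $T_k\leqslant C$ in $B_1$ for large $k$.

\medskip
{\it Case 2: there is no such point.}

Then Lemma \ref{le5.4} applies. We prove (ii) with $\beta=\frac78$, in three steps.

\medskip
1. We claim that for each $\delta>0$,
\begin{equation}\label{filled}
v_k(\cdot,\delta)>0\ \hbox{ on }\bar B_1\quad\hbox{for all large }k .
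\end{equation}
If $t_*=0$, this follows from Lemma \ref{le4.1} (2). If $t_*>0$, then $0\in A$, since $T_V(0)=0$. The origin is not a regular point of $V$, for otherwise $x_0$ would be regular by Lemma \ref{le4.2}. So it belongs to no $H_i$, and $V>0$ for $0<t<t_*$. This implies (\ref{filled}), because positivity persists.

Since $V(0,t)=0$ for $t<0$, Lemma \ref{le5.4} (2) also shows that
\begin{equation}\label{past}
\hbox{every }y\in B_1\hbox{ with }T_V(y)<0\hbox{ belongs to some }H_i .
\end{equation}

\medskip
2. Let $y_k\in\bar B_{7/8}$ be singular points of $v_k$, and suppose that $T_k(y_k)\leqslant-\delta<0$ along a subsequence. We may assume that $y_k\to y$. Then $T_V(y)\leqslant-\delta$ by Lemma \ref{le4.1} (3), so $y$ is regular for $V$ by (\ref{past}). This contradicts Lemma \ref{le4.2}. Together with (\ref{filled}), this shows that $T_k\to0$ uniformly on the singular points of $v_k$ in $\bar B_{7/8}$. That is the oscillation estimate in (ii).

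\medskip
3. Fix $\varphi\in C^1_c(B_{7/8})$ with $0\leqslant\varphi\leqslant1$ and $\varphi=1$ on $B_{3/4}$. Set $E^k_\lambda(t):=\int\varphi^2\rho^k_\lambda(\cdot,t)\,dy$, and let $\delta\in(0,\frac18)$.

By Lemma \ref{le4.1} (4) and continuity, there is a point $y_\delta$ with $|y_\delta|\leqslant\frac35$ and $T_V(y_\delta)=-\delta$. By (\ref{past}), it belongs to some $H_i$. Consider the flat $(n-1)$-dimensional disc
\[
Z:=\{y\;|\;\ell_i(y,-\delta)=0,\ |y|\leqslant\tfrac7{10}\}.
\]
Its radius is at least $\frac13$, and $V=(\ell_i)_+$ near $Z\times\{-\delta\}$.

Take segments of a small fixed length, normal to $Z$ and centered on it. By Lemma \ref{le4.2} and the compactness of $Z$, for large $k$ we have $|\nabla v_k(\cdot,-\delta)|\leqslant2|\nabla\ell_i|$ on these segments wherever $v_k>0$. By Lemma \ref{le4.1} (3), $v_k(\cdot,-\delta)$ is zero at one end of each segment and positive at the other. Integrating the derivative of $v_k/(\lambda+v_k)$ along the segments, we obtain
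\[
\varliminf_{\lambda\searrow0}E^k_\lambda(-\delta)\geqslant\frac{\cH^{n-1}(Z)}{2|\nabla\ell_i|}\geqslant c_0>0 .
\]
There are at most two waves, so $c_0$ can be chosen independently of $\delta$. On the other hand, $E^k_\lambda(\delta)\to0$ as $\lambda\searrow0$, by (\ref{filled}).

It remains to bound the flux in (\ref{identity}). Since $v_k(\cdot,-1)=0$ in $B_1$, (\ref{layer}) gives $E^k_\lambda\leqslant C$ on $[-1,1]$. Using (\ref{energy}), we get
\begin{align*}
\Big|2\int_{-\delta}^\delta\!\int\rho^k_\lambda\,\varphi\,\nabla\varphi\cdot\nabla v_k\Big|
&\leqslant2\Big(\int_{-\delta}^\delta E^k_\lambda\,dt\Big)^{1/2}\Big(\int|\nabla\varphi|^2\int_{-\delta}^\delta\rho^k_\lambda|\nabla v_k|^2\,dt\,dy\Big)^{1/2}\\
&\leqslant C\sqrt\delta ,
\end{align*}
where $C$ does not depend on $k$, $\lambda$ or $\delta$. Fix $\delta$ so that $C\sqrt\delta\leqslant c_0/2$. Then (\ref{identity}) on $[-\delta,\delta]$ yields, for large $k$,
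\[
\varliminf_{\lambda\searrow0}\int_{-\delta}^\delta\!\int\varphi^2\sigma^k_\lambda\,(\Delta v_k+\theta\tau_k)\geqslant\frac{c_0}2 .
\]
The integrand is nonnegative, so (\ref{scaling}) gives the first inequality in (ii).
\end{proof}

\subsection{Proof of Theorem \ref{mainth}}

The set $D$ is a countable union of sets $U$ as above, each considered with $I=(s,\infty)$ for a small $s>0$. So it suffices to prove the first two assertions for $\Sigma\cap U$.

\medskip
1. Let $x_0\in\Sigma\cap U$. We know that $v_k(0,-\frac1{16})=0$ and that $v_k(y_*,-\frac1{16})$ has a positive limit. The H\"older continuity of $v$ therefore gives $M_k\leqslant Cr_k^\alpha$. In either alternative of Proposition \ref{prop2},
\[
\nu(B^k)\geqslant c\,r_k^{n-2}\tau_k=c\,r_k^n/M_k\geqslant c'\,r_k^{n-\alpha}.
\]
Thus the finite measure $\nu$ has positive upper $(n-\alpha)$-density at every point of $\Sigma\cap U$. By the standard density theorem (\cite{Mat}, Theorem 6.9), $\Sigma\cap U$ is a countable union of sets of finite $\cH^{n-\alpha}$ measure.

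\medskip
2. For a positive integer $j$, let $S_j$ be the set of $x\in\Sigma\cap U$ with the following property. For every $\vep>0$ there is a closed ball $B\subset U$, centered at $x$ and of radius $r<\vep$, such that
\begin{equation}\label{cover}
r^{n-2}\osc_{\Sigma\cap B}T\leqslant j\,\nu(B\setminus\Sigma)+\vep\,\nu(B).
\end{equation}
A point satisfying alternative (i) belongs to $S_j$ for large $j$, and a point satisfying (ii) belongs to $S_1$. Hence $\Sigma\cap U=\bigcup_jS_j$.

Fix $j$ and $\vep$. By the Besicovitch covering theorem (\cite{Mat}, Theorem 2.7), $S_j$ is covered by countably many balls $B_i$ that satisfy (\ref{cover}), have radii $r_i<\vep$, and overlap at most $N(n)$ times. Let $J_i$ be the smallest closed interval containing $T(\Sigma\cap B_i)$, and define
\[
f_\vep(t):=\sum_ir_i^{n-2}\,{\bf 1}_{J_i}(t),\qquad
U_\vep:=\{x\in U\;|\;0<{\rm dist}(x,\Sigma\cap\bar U)<\vep\}.
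\]
The set $\Sigma\cap\bar U$ is compact, so $B_i\setminus\Sigma\subset U_\vep$. Summing (\ref{cover}), we obtain
\[
\int f_\vep(t)\,dt\leqslant N(n)\big[\,j\,\nu(U_\vep)+\vep\,\nu(U)\big].
\]
The sets $U_\vep$ decrease to the empty set as $\vep\searrow0$, and $\nu$ is finite. So the right side tends to zero. Along a sequence $\vep\searrow0$, we then have $f_\vep(t)\to0$ for almost every $t$.

For each $t$, the balls $B_i$ with $t\in J_i$ cover $S_j\cap\{T=t\}$. Therefore $\cH^{n-2}(S_j\cap\{T=t\})=0$ for almost every $t$. Taking the union over $j$ and using Lemma \ref{le2.2} proves the second assertion.

\medskip
3. When $n=2$, $\cH^{n-2}$ is the counting measure. So $\Sigma\cap\partial\Omega(t)$ is empty for almost every $t$.

Now let $u_0$ have compact support contained in $\Omega(t_w)$. Each $\Omega(t)$ is bounded, so for $t_w<t_1<t_2$ the set $\{t_1\leqslant T\leqslant t_2\}$ is a compact subset of $D$. It follows that $T(\Sigma)\cap(t_w,\infty)$ is relatively closed, and we have just seen that it has measure zero. For every other $t>t_w$, the set $\partial\Omega(t)=\{T=t\}$ is a compact level set near which $T$ is smooth and $\nabla T\neq0$. Hence it is a finite union of disjoint closed smooth curves. \qed

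\section{Conclusion}

For arbitrary integrable data, the moving free boundary of the porous medium equation is smooth outside a closed set of dimension less than $n$. In the plane it is smooth everywhere at almost every time. The argument uses no monotonicity formula. Its place is taken by the transport identity for the hodograph derivative, which limits the total amount of non-planar behaviour near the free boundary. Trapping between shifted waves then turns planar behaviour into smoothness. We have not determined whether the singular set always has dimension at most $n-1$, or whether smoothness at almost every time also holds in three dimensions.

\end{document}
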